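\documentclass{article}
\usepackage{amsthm,amssymb,amsmath}
\usepackage{titlesec}
\titleformat{\subsection}[runin]{\normalfont\it}{\thesubsection}{.5em}{}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\def\RR{\mathbb R}\def\NN{\mathbb N}\def\PP{\mathbb P}\def\QQ{\mathbb Q}
\def\EE{\mathbb E}\def\MM{\mathbb M}\def\cH{\mathcal H}
\def\D{\mathrm d}\def\e{\mathrm e}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ent}{Ent}

\begin{document}
\title{Directed Polymers in Spatially Correlated Environment beyond Intermediate Disorder: Log-concavity and a Comparison Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Brownian directed polymer in a Gaussian environment that is white in time and has an arbitrary stationary spatial covariance with integrable spectral density. We prove that the path and the environment seen from the path have a jointly log-concave law, in every dimension and at every temperature. We deduce that the centered log-partition function at time $t$ is a Lipschitz function of the spectral amplitude of the environment, with values in $L^2$ and with constant $\sqrt t$. This comparison extends to the stochastic heat equation with fractional or white noise.

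As consequences, the free energy is $C^{1,1}$, so there is no first order transition at any temperature. The log-partition function has exponential tails and optimal small ball bounds at the scale of its standard deviation. The continuum polymer is stable under temperature changes below the Fisher--Huse scale. Finally, the fractional stochastic heat equation describes the polymer for inverse temperatures $n^{-\delta}$ with $\delta_H<\delta<H/2$, where $\delta_H\to0$ as $H\to1$.\newline
{\bf Key words}: directed polymer, stochastic heat equation, fractional noise, log-concavity, free energy, temperature chaos\newline
{\bf 2020 MR Subject Classification}: 60K37, 60H15, 82B44, 60E15.
\end{abstract}

\section{Introduction}

We consider a directed polymer in a spatially correlated medium, at times so large that the disorder is no longer a perturbation. Let $\xi$ be a white noise on $\RR_+\times\RR^d$ with law $\QQ$. Let $a\in L^2(\RR^d)$ be real and even, and let $\psi_a$ be its unitary Fourier transform. The environment is the moving average $\int\psi_a(y-x)\xi(s,y)\D y$. Its spatial covariance is
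$$\gamma_a(x)=\int \e^{\imath k\cdot x}a(k)^2\D k,$$
and we call $a$ the {\it amplitude}. The energy of a continuous path $X$ is
$$\cH_a(X)=\cH_a^\xi(X)=\int_0^t\!\!\int_{\RR^d}\psi_a(y-X_s)\,\xi(\D s\,\D y).$$
Let $\PP$ be the law on $[0,t]$ of a Brownian motion started at the origin (the free case) or of a Brownian bridge (the pinned case). Put
\begin{equation}\label{Z}
Z_t(a)=\EE_\PP\,\e^{\cH_a(X)-t\|a\|_2^2/2},\qquad F_t(a)=\log Z_t(a).
\end{equation}
The inverse temperature $\beta$ enters through the amplitude $\beta a$. Sampling first the environment and then the polymer gives the joint law
$$\MM_a(\D\xi,\D X)=Z_t(a)^{-1}\e^{\cH_a(X)-t\|a\|_2^2/2}\,\QQ(\D\xi)\PP(\D X).$$
In $d=1$ the definition extends to
$$a_H(k)=|k|^{1/2-H},\qquad 1/2\le H<1.$$
The pinned $Z_t(a_H)$, multiplied by the heat kernel, solves the stochastic heat equation (SHE for short) with Dirac initial data. The noise is fractional in space with Hurst parameter $H$, and is white when $H=1/2$.

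Alberts, Khanin and Quastel \cite{AKQ} obtained the white noise SHE from polymers of length $n$ with $\beta\asymp n^{-1/4}$. Rang \cite{Rang} obtained the fractional SHE from a correlated moving average with $\beta\asymp n^{-H/2}$; see \cite{CR} for heavy tails. These results rest on chaos expansions, and they concern the SHE at bounded times. The motivation in \cite{Rang}, which goes back to \cite{MHKZ}, is the strong disorder behavior. There the expansions give little information, and no exact formula is known in the presence of correlations. Lacoin \cite{Lacoin} proved bounds on the free energy and on the exponents, and critical correlations were recently treated in \cite{BC,CRW}.

Our main result is a convexity property that holds at every strength of the disorder. Define the {\it environment seen from the polymer} by
$$\tilde\xi(s,y)=\xi(s,y+X_s).$$
Theorem \ref{main} states that
\begin{center}
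{\it under $\MM_a$ the pair $(X,\tilde\xi)$ is log-concave,\\ and it is at least as log-concave as white noise in $\tilde\xi$.}
\end{center}
For a fixed environment the energy landscape has many valleys. But in the frame of the path, the logarithm of the relative weight of any competing path is an affine function of $(X,\tilde\xi)$. This is the source of the convexity.

The energy is a linear function of $\tilde\xi$, so the Brascamp--Lieb inequality applies to it. This leads to the comparison
\begin{equation}\label{introcomp}
\Var\big(F_t(a)-F_t(a')\big)\le t\,\|a-a'\|_2^2 ,
\end{equation}
and to a version for singular noise (Theorem \ref{comp}). The Poincar\'e inequality for $\xi$ does not give \eqref{introcomp}. It bounds the left side in terms of a distance between the two polymer measures, which are very sensitive to perturbations. We draw the following consequences.

\smallskip
(a) {\it The SHE beyond intermediate disorder} (Theorem \ref{beyond}). Let $1/2<H<1$ and let $a-a_H$ be bounded. Take $\beta=n^{-\delta}$ with
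$$\delta_H:=\frac{3H(1-H)}{(3-2H)(1+H)}<\delta<\frac H2 .$$
Then the centered log-partition function agrees, to leading order, with that of the fractional SHE at the diverging time $n\beta^{2/H}$. As $H\to1$, this range fills the whole interval between intermediate disorder and fixed temperature.

\smallskip
(b) {\it No first order transition} (Theorem \ref{free}). The free energy is concave and $C^{1,1}$ in $\beta$, in every dimension. Hence the mean replica overlap converges at every temperature. The usual convexity argument gives this only outside a countable set of temperatures \cite[Section 1.2]{Lacoin}. For independent lattice disorder, smoothness at the critical point itself is proved in \cite{Lacoin2}.

\smallskip
(c) {\it Fluctuations at the true scale} (Theorem \ref{fluct}). Let $\sigma^2=\Var F_t$. Then $F_t$ has exponential tails at scale $1+\sigma$, and it lies in a given unit interval with probability $O(1/(1+\sigma))$. The constants are absolute. Concentration of this kind is the unproved hypothesis behind the KPZ relation in \cite{Chatterjee}. A stretched exponential form was obtained for planar isotropic first passage percolation in \cite{BSS}, by a multiscale analysis.

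\smallskip
(d) {\it Stability in temperature} (Theorem \ref{temp}). Fisher and Huse \cite{FH} predicted energy fluctuations of order $t^{1/2}$, and hence an onset of temperature chaos at $|\beta'-\beta|\approx t^{-1/6}$ for short-range disorder in $d=1$. For the continuum polymer, Ganguly, Ginsburg and Himwich \cite{GGH} proved decorrelation when $\beta'/\beta\to\infty$ and formulated a conjecture for the sharp threshold. We prove stability throughout the predicted range. For perturbations of the disorder see \cite{GH}.

\smallskip
(e) {\it The environment along the path} (Theorem \ref{local}). Its empirical averages converge at every temperature, and their limits are Lipschitz in the amplitude. The corresponding convergence for geodesics is known for generic weight laws \cite{Bates} and in an integrable model \cite{MSZ}.

\smallskip
We comment on the ingredients and on the limits of the results. Invariance of the environment under shears is a standard tool; see \cite{FH,BCK,DEHP}. Log-concavity of the location of the maximum of a Brownian motion minus a parabola was proved in \cite{BW} from explicit formulas. To our knowledge, it has not been observed before that shear invariance makes the environment seen from the polymer log-concave. The proof needs a Gaussian reference path, so it does not cover the simple random walk of \cite{Rang}. We do not construct a scaling limit at fixed temperature, and the case $\delta=0$ in (a) remains open.

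The paper is organized as follows. Section 2 contains notations and preliminary estimates. Section 3 lists the facts about log-concave measures that we use. In Section 4 we prove the two main theorems and (a). In Section 5 we prove (b)--(e).

\section{Some notations and a lower bound for the fluctuations}

We write $\EE$, $\Var$ for expectation and variance under $\QQ$. The bracket $\langle\cdot\rangle$ is the average under the polymer measure in a fixed environment, and $X,X'$ are independent samples. Constants $C,c>0$ may change from line to line.

An amplitude is {\it regular} if it is in $L^2(\RR^d)$. It is {\it admissible} if it is regular, or if $d=1$ and
$$\|a\|_*=\inf\{\|a_1\|_2+\|a_2\|_\infty:\ a=a_1+a_2\}<\infty .$$
Each $a_H$ is admissible. For such amplitudes $Z_t(a)$ is defined by its Wiener chaos series. By Lemma \ref{moments} it is the limit of \eqref{Z} along the truncations $a\mathbf 1_{[-n,n]}$.

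\subsection{Three identities.}
For a deterministic measurable path $\phi$, the field $\xi^\phi(s,y)=\xi(s,y+\phi_s)$ is again a white noise, and
\begin{equation}\label{shear}
\cH_a^{\xi^\phi}(X)=\cH_a^\xi(X+\phi).
\end{equation}
So the law of the pinned partition function does not depend on the endpoints, and we take both to be $0$. Under $\QQ\otimes\PP$, the field $\tilde\xi=\xi^X$ is a white noise independent of $X$. It is therefore also well defined under $\MM_a$ for regular $a$.

Next, cut $[0,t]$ into slabs $[t_{i-1},t_i]$. Let $Y_i(x,y)$ be the partition function of slab $i$, pinned at $x$ and $y$. The fields $Y_i$ are independent, have mean one, and satisfy
\begin{equation}\label{slab}
Z_t=\EE_\PP\prod_iY_i(X_{t_{i-1}},X_{t_i}),\qquad
\langle g(X_{t_{i-1}},X_{t_i})\rangle=\frac{\int gY_i\,\D\nu_i}{\int Y_i\,\D\nu_i}.
\end{equation}
Here $\nu_i$ is a random probability measure depending only on the noise outside slab $i$. The density $Z_t^{-1}\prod_iY_i$ also defines the finite dimensional distributions of the polymer for admissible amplitudes.

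Finally, Brownian scaling in $d=1$ gives, jointly in $a$,
\begin{equation}\label{scaling}
F_t(a)\stackrel{D}{=}F_{t/L^2}(a^{(L)}),\qquad a^{(L)}(k)=L^{1/2}a(k/L).
\end{equation}
In particular $(\beta a_H)^{(L)}=a_H$ for $L=\beta^{-1/H}$.

\subsection{Moments at bounded times.}
The following estimates are of a standard kind. We need their uniformity in the amplitude.

\begin{lemma}\label{moments}
Let $d=1$, $p\ge2$, $\|a\|_*\le M$ and $t\le T$. There is $C=C(p,M,T)$ such that, for $j=1,2$,
$$\|Z_t(a)\|_{L^p}+\|Z_t(a)^{-1}\|_{L^p}\le C,\qquad
\big\|\partial_u^jZ_t(a+ub)|_{u=0}\big\|_{L^p}\le C\|b\|_*^j .$$
Along the truncations of $a$, the variables $Z_t$, $Z_t^{-1}$ and $F_t$ converge in $L^p(\QQ)$.
\end{lemma}

\begin{proof}
The free case is a mixture of pinned cases, so it is enough to treat the latter. We allow complex amplitudes for the moment. The $m$th chaos of $Z_t(a)$ has squared norm
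\begin{equation}\label{chaos}
\int_{0<s_1<\dots<s_m<t}\int_{\RR^m}\prod_{i=1}^m|a(k_i)|^2\,
\big|\EE_\PP\e^{\imath\sum k_iX_{s_i}}\big|^2\,\D\mathbf k\,\D\mathbf s .
\end{equation}
Use $|a|^2\le2|a_1|^2+2\|a_2\|_\infty^2$ and invert the Fourier transform. This bounds \eqref{chaos} by
$$\frac1{m!}\EE_{\PP\otimes\PP}\big(2t\|a_1\|_2^2+4\pi\|a_2\|_\infty^2L_t\big)^m,$$
where $L_t$ is the occupation density at $0$ of the difference of two bridges. The variable $L_t/\sqrt t$ has a fixed Rayleigh law, so \eqref{chaos} is at most $(C\|a\|_*^2\sqrt{mt})^m/m!$. By hypercontractivity the chaos series converges in $L^p$, uniformly on $\{\|a\|_*\le M\}$, and
\begin{equation}\label{short}
\|Z_t(a)-1\|_{L^p}\le Ct^{1/4}.
\end{equation}
Thus $u\mapsto Z_t(a+ub)$ is entire with values in $L^p$. Cauchy's estimate on $|u|=1/\|b\|_*$ bounds its derivatives. Dominated convergence in \eqref{chaos} gives the convergence of $Z_t$ along truncations.

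For the negative moments, let $a$ be real and regular. Let $(\mathcal F_s)$ be the filtration of the noise. Then $N_s=\EE[Z_t|\mathcal F_s]$ is a positive continuous martingale. Given $\mathcal F_s$, the ratio $Z_t/N_s$ is a mixture of pinned partition functions on $[s,t]$. By \eqref{short},
$$\EE[(Z_t/N_s-1)^2|\mathcal F_s]\le C\sqrt t .$$
By continuity this also holds at stopping times. By Doob's inequality, after any stopping time $N$ is halved with conditional probability at most $4C\sqrt t$. Hence $\QQ(Z_t\le2^{-j})\le(4C\sqrt t)^j$, which bounds $\EE Z_t^{-p}$ for $t\le t_0(p,M)$. For larger $t$, use $Z_t^{-p}\le\EE_\PP\prod_iY_i^{-p}$ with slabs shorter than $t_0$.

Fatou's lemma extends the bound to admissible $a$. The convergence of $Z_t^{-1}$ and $F_t$ then follows from H\"older's inequality.
\end{proof}

\subsection{A lower bound.}
The next exponent is the one predicted in \cite{MHKZ} for strong correlations. The bound is a variant of those in \cite{Lacoin}.

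\begin{prop}\label{lower}
Let $\chi=H/(3-H)$. Then $\Var F_t(a_H)\ge ct^{2\chi}$ for all large $t$.
\end{prop}

\begin{proof}
By Lemma \ref{moments} it suffices to prove this uniformly for $a=a_H\mathbf 1_{[-n,n]}$, $n\ge1$. Put $\sigma^2=\Var F_t(a)$, fix $s\le t$, and let $\phi_r=\EE_\PP X_rX_s$. The Cameron--Martin formula and \eqref{shear} give
$$\log\langle\e^{\theta X_s}\rangle=\tfrac12\theta^2\phi_s+F_t(a;\xi^{\theta\phi})-F_t(a;\xi).$$
Using this for $\pm\theta$ and Jensen's inequality, we get $\theta\,\EE\langle|X_s|\rangle\le1+\theta^2t/2+4\sigma$ for $\theta>0$. Therefore
$$\EE\langle|X_s|\rangle\le\ell:=5\sqrt{t(1+\sigma)} .$$
It follows that $|\EE\langle\e^{\imath kX_s}\rangle|\ge1/2$ for $|k|\le1/(2\ell)$. Projecting $F_t$ on the first chaos yields, for $t\ge1$,
$$\sigma^2\ge\int_0^t\!\!\int a(k)^2|\EE\langle\e^{\imath kX_s}\rangle|^2\D k\,\D s\ge ct\ell^{2H-2}.$$
So $(1+\sigma)^{3-H}\ge ct^H$.
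\end{proof}

\section{Log-concave measures}

A locally finite measure $\mu$ on $\RR^m$ is log-concave if
\begin{equation}\label{BM}
\mu(\lambda K+(1-\lambda)K')\ge\mu(K)^\lambda\mu(K')^{1-\lambda}
\end{equation}
for all compact $K,K'$ and $0<\lambda<1$. We use three classical facts.

\smallskip
(F1) Integrating a log-concave function over some of its variables gives a log-concave function of the others \cite{Prekopa}.

\smallskip
(F2) An absolutely continuous measure is log-concave if and only if it has a log-concave density \cite{Borell}. Property \eqref{BM} passes to vague limits, as one sees by applying it to small neighborhoods of $K$ and $K'$.

\smallskip
(F3) Let the probability measure $\mu$ have density $\exp(-|z|^2/2-U(z))$ with $U$ convex, and let $\Phi$ be $\Lambda$-Lipschitz. Then
\begin{equation}\label{BL}
\Var_\mu\Phi\le\Lambda^2,\qquad \EE_\mu\e^{\lambda(\Phi-\EE_\mu\Phi)}\le\e^{\lambda^2\Lambda^2/2}\quad(\lambda\in\RR).
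\end{equation}
See \cite{BL} and \cite[Chapter 5]{BGL}. By the variational formula for the relative entropy $\Ent$, the second bound implies
\begin{equation}\label{T1}
|\EE_{\mu'}\Phi-\EE_\mu\Phi|\le\Lambda\sqrt{2\Ent(\mu'|\mu)}.
\end{equation}

\section{The environment seen from the polymer and the comparison of partition functions}

\subsection{Main results.}
Fix times $0<s_1<\dots<s_l\le t$, with $s_l<t$ in the pinned case. Fix orthonormal $f_1,\dots,f_m\in L^2([0,t]\times\RR^d)$.

\begin{thm}\label{main}
{\rm(i)} Let $d\ge1$ and let $a$ be regular. Under $\MM_a$ the vector
$$\big(X_{s_1},\dots,X_{s_l};\ \tilde\xi(f_1),\dots,\tilde\xi(f_m)\big)$$
has a density $\exp(-|z|^2/2-U(x,z))$ on $\RR^{dl}\times\RR^m$, with $U$ jointly convex.

{\rm(ii)} Let $a$ be admissible. The law of $(X_{s_1},\dots,X_{s_l})$, averaged over the environment, is log-concave. Moreover, if
$$S(v)=\EE\min\{1,\e^{-v}Z_t(a)\},\qquad v\in\RR,$$
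then $S$ and $1-S$ are both log-concave.
\end{thm}

The proof rests on the same statement for step paths. Take a partition $0=t_0<\dots<t_N=t$ that contains the $s_i$. Let $x$ be the vector of those positions $X_{t_i}$ that are not fixed by the boundary conditions. Let $\bar x$ be the step path equal to $X_{t_{i-1}}$ on $[t_{i-1},t_i)$. Define $Z^N$, $\MM^N$ and $S^N$ as before, with $\cH_a(\bar x)$ in place of $\cH_a(X)$. The next two lemmas are proved in Section 4.2.

\begin{lemma}\label{discrete}
Let $a$ be regular. Under $\MM^N$, the vector $(x;\xi^{\bar x}(f_1),\dots,\xi^{\bar x}(f_m))$ has a density $\exp(-|z|^2/2-U_N(x,z))$ with $U_N$ convex. The functions $S^N$ and $1-S^N$ are log-concave.
\end{lemma}

\begin{lemma}\label{second}
Let $d=1$, let $a,b$ be regular, and let $\|a\|_*\le M$. Then
$$-\partial_u^2\,\EE F_t(a+ub)\big|_{u=0}\le C_M(1+t)\|b\|_*^2 .$$
\end{lemma}

\begin{proof}[Proof of Theorem \ref{main}]
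Let $a$ be regular and let the mesh of the partition tend to zero. Given $X$, the difference $\cH_a(X)-\cH_a(\bar x)$ is centered Gaussian with variance
$$2\int_0^t\big(\gamma_a(0)-\gamma_a(X_s-\bar x_s)\big)\D s .$$
This is bounded and tends to zero. So $\e^{\cH_a(\bar x)}\to\e^{\cH_a(X)}$ in every $L^p(\QQ\otimes\PP)$, and $Z^N\to Z_t$ in every $L^p(\QQ)$. By Jensen's inequality $1/Z^N$ is bounded in every $L^p$. Hence $\MM^N\to\MM_a$ in total variation.

Translations act continuously on $L^2$, so $\xi^{\bar x}(f_j)\to\tilde\xi(f_j)$ in $L^2(\QQ\otimes\PP)$. Thus the law $\mu_N$ of $((X_{s_i})_i;(\xi^{\bar x}(f_j))_j)$ under $\MM^N$ converges weakly to the law $\mu$ in (i). By Lemma \ref{discrete} and (F1), the measures $\e^{|z|^2/2}\mu_N$ are log-concave. They converge vaguely to $\e^{|z|^2/2}\mu$. Also $\mu$ is absolutely continuous, because $\MM_a\ll\QQ\otimes\PP$. Now (F2) gives (i).

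For regular $a$, part (ii) follows from (F1) and the pointwise convergence $S^N\to S$. For admissible $a$ we truncate. By Lemma \ref{moments}, the functions $S$ converge pointwise and the densities $Z_t^{-1}\prod_iY_i$ converge in $L^1(\QQ\otimes\PP)$. Both assertions pass to the limit.
\end{proof}

We now compare different environments. All partition functions are built from the same white noise $\xi$.

\begin{thm}\label{comp}
{\rm(i)} Let $d\ge1$ and let $a,a',b$ be regular. Then
\begin{equation}\label{key}
\Var\big(\partial_uF_t(a+ub)\big)\le-\partial_u^2\,\EE F_t(a+ub)\le t\|b\|_2^2,
\end{equation}
and $\Var(F_t(a)-F_t(a'))\le t\|a-a'\|_2^2$.

{\rm(ii)} Let $d=1$ and $\|a\|_*,\|a'\|_*\le M$. Then
\begin{equation}\label{singular}
\Var\big(F_t(a)-F_t(a')\big)\le C_M(1+t)\|a-a'\|_*^2 .
\end{equation}

{\rm(iii)} The map $a\mapsto\EE F_t(a)$ is concave on the space of admissible amplitudes.
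\end{thm}

\begin{proof}
Take brackets and $\MM$ at the amplitude $a+ub$. Differentiating \eqref{Z} gives
\begin{align}
\partial_uF_t&=\langle\cH_b\rangle-t\int(a+ub)b\,\D k,\nonumber\\
\partial_u^2F_t&=\langle\cH_b^2\rangle-\langle\cH_b\rangle^2-t\|b\|_2^2.\label{d2}
\end{align}
Gaussian moment bounds allow us to exchange these derivatives with $\EE$. The right inequality in \eqref{key} is immediate. By \eqref{shear},
$$\cH_b(X)=\tilde\xi(\mathbf 1_{[0,t]}\otimes\psi_b).$$
This is a linear functional of $\tilde\xi$ with squared norm $t\|b\|_2^2$. Theorem \ref{main} and \eqref{BL} therefore give
\begin{equation}\label{total}
t\|b\|_2^2\ge\Var_{\MM}\cH_b=\Var\langle\cH_b\rangle+\EE\big[\langle\cH_b^2\rangle-\langle\cH_b\rangle^2\big].
\end{equation}
By \eqref{d2}, this is the left inequality in \eqref{key}.

With $b=a'-a$, Minkowski's inequality gives
$$\Var\big(F_t(a')-F_t(a)\big)^{1/2}\le\int_0^1\big(-\partial_u^2\EE F_t(a+ub)\big)^{1/2}\D u .$$
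This completes (i). Together with Lemma \ref{second}, it gives (ii) for regular amplitudes. Part (iii) for regular amplitudes follows from \eqref{key}. Truncation does not increase $\|\cdot\|_*$, so Lemma \ref{moments} extends (ii) and (iii) to admissible amplitudes.
\end{proof}

\begin{remark}
{\rm For $H=1/2$, Theorem \ref{main}(ii) concerns the continuum directed random polymer. Its averaged law, rescaled, converges to that of the geodesic of the directed landscape \cite{DZ,Wu}. By (F2), this geodesic has log-concave finite dimensional distributions.}
\end{remark}

\subsection{The proofs of the lemmas.}
We begin with the change of variables on which the paper rests.

\begin{proof}[Proof of Lemma \ref{discrete}]
Under $\PP$, the vector $x$ has density $\e^{-\kappa_0-q(x)}$, where $q(x)=\frac12x\cdot Ax$ and $A$ is positive definite. Put $\kappa=\kappa_0+t\|a\|_2^2/2$.

Fix $x$ and set $\eta=\xi^{\bar x}$, which has law $\QQ$. In the integral defining $Z^N(\xi)$, write the variable of integration as $x+y$. By \eqref{shear},
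\begin{equation}\label{ZV}
Z^N(\xi)=\int\e^{\cH_a^\eta(\bar y)-\kappa-q(x+y)}\D y=\e^{V(\eta,x)-\kappa-q(x)},
\end{equation}
where
\begin{equation}\label{V}
V(\eta,x)=\log\int\exp\big\{\cH_a^\eta(\bar y)-x\cdot Ay-q(y)\big\}\D y .
\end{equation}
The Gibbs weight of $x$ itself is $\e^{\cH_a^\eta(0)-\kappa-q(x)}$. When we divide it by \eqref{ZV}, the term $q(x)$ cancels. So the law of $(\eta,x)$ under $\MM^N$ is
\begin{equation}\label{law}
\exp\{\cH_a^\eta(0)-V(\eta,x)\}\,\QQ(\D\eta)\,\D x .
\end{equation}
Integrating $\min\{1,\e^{-v}Z^N\}$ against \eqref{law} gives
\begin{equation}\label{SN}
S^N(v)=\iint\exp\big\{\cH_a^\eta(0)-\max\big(V(\eta,x),\,q(x)+\kappa+v\big)\big\}\,\QQ(\D\eta)\,\D x .
\end{equation}
For each $y$, the exponent in \eqref{V} is affine in $(\eta,x)$. By H\"older's inequality, $V$ is jointly convex. Hence the integrands in \eqref{law} and \eqref{SN} are log-concave in all their variables, including $v$.

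To apply (F1) we reduce to finitely many coordinates. Complete $f_1,\dots,f_m$ to an orthonormal basis $(f_j)$, and put $\zeta_j=\eta(f_j)$. For $n\ge m$, let $\cH^{(n)}(y)$ be the conditional expectation of $\cH_a^\eta(\bar y)$ given $\zeta_1,\dots,\zeta_n$. It is linear in these coordinates. Define $V_n$ by \eqref{V} with $\cH^{(n)}$. By (F1),
$$g_n(x,z)=\EE\big[\e^{\cH^{(n)}(0)-V_n(\eta,x)}\,\big|\,(\zeta_1,\dots,\zeta_m)=z\big]$$
is log-concave.

Fix $(x,z)$. Under this conditioning the $\cH^{(n)}(y)$ are Gaussian, with means and variances bounded uniformly in $y$ and $n$. They converge in $L^2$ for each $y$. So $\e^{V_n}\to\e^V$ in every $L^p$. Jensen's inequality in \eqref{V} shows that $\e^{-V_n}$ is bounded in every $L^p$. Thus $g_n$ converges pointwise to the corresponding conditional expectation $g$ for \eqref{law}, and $g$ is log-concave. The required density is $(2\pi)^{-m/2}\e^{-|z|^2/2}g(x,z)$.

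The same truncation of \eqref{SN} gives log-concave functions of $v$. Their integrands are at most $\e^{\cH^{(n)}(0)-q(x)-\kappa-v}$, so they converge to $S^N$ by uniform integrability.

Finally, let $\mathcal E$ be an independent exponential variable of mean one. Then
$$1-S^N(v)=\mathrm{Prob}(\log Z^N+\mathcal E\le v).$$
Truncating $\xi$ as above shows that $\log Z^N$ is a limit in probability of convex functions $G_n(\zeta)$ of finitely many standard Gaussian variables. The sets $\{(\zeta,w,v):G_n(\zeta)+w\le v\}$ are convex, and the density of $(\zeta,\mathcal E)$ is log-concave. By (F1) and passage to the limit, $1-S^N$ is log-concave.
\end{proof}

\begin{proof}[Proof of Lemma \ref{second}]
Cut $[0,t]$ into $\lceil t\rceil$ slabs of length at most one, and let a dot denote $\partial_u$ at $u=0$. By \eqref{slab}, $\ddot F_t$ is the sum of
$$\sum_i\big\langle\ddot Y_i/Y_i-(\dot Y_i/Y_i)^2\big\rangle$$
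and of the variance of $\sum_i\dot Y_i/Y_i$ under the polymer measure. We drop this variance and use the second identity in \eqref{slab}. This gives
$$-\ddot F_t\le\sum_i\Big(\int Y_i\,\D\nu_i\Big)^{-1}\int\big(\dot Y_i^2/Y_i+|\ddot Y_i|\big)\D\nu_i .$$
Condition on $\nu_i$, which is independent of slab $i$. By Jensen's inequality and Lemma \ref{moments}, the first factor has $L^2$ norm at most $C_M$. By the inequalities of Minkowski and H\"older and the same lemma, the second has $L^2$ norm at most $C_M\|b\|_*^2$. Summing over $i$ completes the proof.
\end{proof}

\subsection{The stochastic heat equation beyond intermediate disorder.}
Let $d=1$ and $1/2<H<1$. We consider amplitudes for which $a-a_H$ is bounded. This holds whenever $\psi_a(x)-c_H|x|^{H-3/2}$ is integrable, for the appropriate constant $c_H$. An example is $\psi_a(x)=c_H(1+|x|)^{H-3/2}$, the continuum form of the kernel in \cite{Rang}. By \eqref{scaling}, $F_n(\beta a_H)$ has the law of $F_T(a_H)$ with $T=n\beta^{2/H}$. The intermediate disorder regime is the one in which $T$ stays bounded.

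\begin{thm}\label{beyond}
Suppose that $a-a_H$ is bounded, $0<\beta\le1$, and $T=n\beta^{2/H}$ is large enough. Then, with $\chi=H/(3-H)$,
\begin{equation}\label{ratio}
\frac{\Var\big(F_n(\beta a)-F_n(\beta a_H)\big)}{\Var F_n(\beta a_H)}\le C\,T^{1-2\chi}\beta^{2-1/H}.
\end{equation}
If $\beta=n^{-\delta}$ with $\delta_H<\delta<H/2$, then $T\to\infty$ and the right side tends to zero. In this case the quadratic Wasserstein distance between the laws of
$$\frac{F_n(\beta a)-\EE F_n(\beta a)}{\sqrt{\Var F_T(a_H)}}\qquad\text{and}\qquad
\frac{F_T(a_H)-\EE F_T(a_H)}{\sqrt{\Var F_T(a_H)}}$$
tends to zero.
\end{thm}

\begin{proof}
Apply \eqref{scaling} with $L=\beta^{-1/H}\ge1$. The time becomes $T$. The amplitudes become $a_H+b$ and $a_H$, where
$$\|b\|_*\le\|b\|_\infty\le C\beta L^{1/2}=CL^{1/2-H}.$$
By \eqref{singular}, the numerator in \eqref{ratio} is at most $CTL^{1-2H}=CT\beta^{2-1/H}$. Proposition \ref{lower} bounds the denominator from below.

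For $\beta=n^{-\delta}$, the right side of \eqref{ratio} is a power of $n$ with exponent
$$(1-2\delta/H)(1-2\chi)-\delta(2H-1)/H .$$
Since $1-2\chi=3(1-H)/(3-H)$, this is negative exactly when $\delta>\delta_H$.
\end{proof}

The estimate holds for every choice of endpoints, with the same coupling. It therefore also compares the joint laws at any finite number of endpoints.

\section{The polymer at fixed temperature}

\subsection{The free energy and the overlap.}
In this subsection the endpoint is free. By Jensen's inequality, $t\mapsto\EE F_t(a)$ is superadditive and nonpositive. It is also locally bounded. So the free energy
$$p(\beta)=\lim_{t\to\infty}t^{-1}\EE F_t(\beta a)$$
exists. Let $\bar\beta_c=\sup\{\beta\ge0:p(\beta)=0\}$ be the threshold of very strong disorder.

\begin{thm}\label{free}
For every admissible $a$, the function $p$ is concave and has a locally Lipschitz derivative. If $a\ne0$ is regular, the following hold in every dimension.

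{\rm(i)} The derivative $p'$ is $\gamma_a(0)$-Lipschitz. In particular, for $\beta\ge\bar\beta_c$,
$$p(\beta)\ge-\tfrac12\gamma_a(0)(\beta-\bar\beta_c)^2 .$$

{\rm(ii)} For every $\beta>0$,
$$\lim_{t\to\infty}\frac1t\,\EE\int_0^t\langle\gamma_a(X_s-X_s')\rangle\,\D s=-\frac{p'(\beta)}\beta .$$

{\rm(iii)} For every $\beta\ge0$ there is $c>0$ such that, for $t\ge1$,
$$ct\le\Var_{\MM_{\beta a}}\cH_a(X)\le\gamma_a(0)\,t,\qquad \Var\langle\cH_a\rangle\le\gamma_a(0)\,t .$$
\end{thm}

\begin{proof}
Put $p_t(\beta)=t^{-1}\EE F_t(\beta a)$. It is concave by Theorem \ref{comp}. For regular $a$, \eqref{key} shows that $p_t(\beta)+K\beta^2/2$ is convex with $K=\|a\|_2^2=\gamma_a(0)$. For admissible $a$ in $d=1$, Lemma \ref{second} and truncation give the same on bounded intervals, with $K$ independent of $t\ge1$. Both properties pass to $p$. Together they mean that $p$ is differentiable and that $p'$ is $K$-Lipschitz.

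The function $p$ is even, concave and nonpositive, and $p(0)=0$. So it vanishes on $[-\bar\beta_c,\bar\beta_c]$, and $p'(\bar\beta_c)=0$ when $\bar\beta_c$ is finite. This gives (i). Concavity and differentiability imply $p_t'\to p'$ everywhere. By Gaussian integration by parts, $-p_t'(\beta)/\beta$ is the quantity whose limit is taken in (ii).

The upper bounds in (iii) follow from \eqref{total}. For the lower bound, condition the polymer on its positions at integer times. The pieces of the path are then independent. Let $g_i(x,y)$ be the variance of the energy of the $i$th unit slab under its pinned polymer measure. Then
$$\Var_{\MM_{\beta a}}\cH_a\ge\sum_{i=1}^{\lfloor t\rfloor}\EE\langle g_i(X_{i-1},X_i)\rangle .$$
By \eqref{slab}, the Cauchy--Schwarz inequality and $\EE Y_i=1$, each term is at least $(\EE\sqrt{g_1(0,0)Y_1(0,0)})^2$. If this constant were zero, we would have $\cH_a(X)=\cH_a(X')$ almost surely for two independent bridges. That would force $\gamma_a$ to be constant, which is impossible for a nonzero $a\in L^2$.
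\end{proof}

\begin{remark}
{\rm The last bound in (iii) is the upper half of the Fisher--Huse prediction for the internal energy. We do not prove a matching lower bound for $\Var\langle\cH_a\rangle$.}
\end{remark}

\subsection{Fluctuations at the scale of the standard deviation.}
The next result requires no knowledge of the fluctuation exponent.

\begin{thm}\label{fluct}
There are absolute constants $C,c>0$ with the following property. Let $a$ be admissible and $t>0$, and put $F=F_t(a)$ and $\hat\sigma^2=1+\Var F$. Then, for all $x\ge0$ and $v\in\RR$,
$$\QQ(|F-\EE F|\ge x\hat\sigma)\le C\e^{-cx},\qquad \QQ(v\le F\le v+1)\le C/\hat\sigma .$$
\end{thm}

\begin{proof}
Let $\hat F=F+\mathcal E$, with $\mathcal E$ an independent exponential variable of mean one. Its variance is $\hat\sigma^2$, and its survival function is the function $S$ of Theorem \ref{main}. So its law is bi-log-concave in the sense of \cite{DKW}. We recall the short argument for such laws.

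Let $f(v)=\EE[\e^{F-v}\mathbf 1_{\{F\le v\}}]$ be the right-continuous density of $\hat F$. Then $f/S$ is nondecreasing, and $f/(1-S)$ is nonincreasing on $\{S<1\}$. Let $v_0$ be the median of $\hat F$ and $h=f(v_0)$. Both ratios equal $2h$ at $v_0$. Hence $f\le2h$ everywhere, and
$$\mathrm{Prob}(|\hat F-v_0|\ge x)\le\e^{-2hx}.$$
The density bound gives $\hat\sigma^2\ge1/(48h^2)$, and the tail bound gives $\hat\sigma^2\le1/(2h^2)$. So $h$ is comparable to $1/\hat\sigma$. The first assertion now follows from
$$|F-\EE F|\le|\hat F-v_0|+|v_0-\EE\hat F|+|\mathcal E-1| .$$
For the second, $(1-\e^{-1})\,\QQ(v\le F\le v+1)\le\mathrm{Prob}(v\le\hat F\le v+2)\le4h$.
\end{proof}

By Chebyshev's inequality, some unit interval has probability at least $c/\hat\sigma$. The second bound is therefore optimal up to the constant.

\subsection{Stability under a change of temperature.}
We return to the SHE in $d=1$, with pinned endpoints.

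\begin{thm}\label{temp}
Let $1/2\le H<1$, $T=\beta^{2/H}t\ge1$ and $1/2\le\beta'/\beta\le2$. Then
$$\Var\big(F_t(\beta'a_H)-F_t(\beta a_H)\big)\le C_H\,T\,(\beta'/\beta-1)^2 .$$
As $T\to\infty$, the correlation of $F_t(\beta a_H)$ and $F_t(\beta'a_H)$ tends to one in each of the following cases:

{\rm(i)} $H=1/2$ and $|\beta'/\beta-1|=o(T^{-1/6})$;

{\rm(ii)} $H>1/2$ and $|\beta'/\beta-1|=o(T^{\chi-1/2})$, where $\chi=H/(3-H)$.
\end{thm}

\begin{proof}
By \eqref{scaling} we may take time $T$ and amplitudes $a_H$ and $(\beta'/\beta)a_H$. The variance bound is then \eqref{singular}. Case (ii) follows from Proposition \ref{lower}.

For white noise, $T^{-1/3}F_T$ converges in law, after a deterministic centering, to a nondegenerate Tracy--Widom variable \cite{ACQ}. By Fatou's lemma, applied to the difference of two independent copies, $\Var F_T\ge cT^{2/3}$ for large $T$. This gives (i).
\end{proof}

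For $t=1$ and $\beta\to\infty$, as in \cite{GGH}, condition (i) reads $|\beta'-\beta|=o(\beta^{1/3})$.

\subsection{The environment along the path.}
Let the endpoint be free. Fix $r\in\NN$, orthonormal $f_1,\dots,f_m\in L^2([0,r]\times\RR^d)$, and a bounded $1$-Lipschitz function $\varphi$ on $\RR^m$. Let $f_j^i$ be the translate of $f_j$ by $i$ in time, and put
$$\Phi_t=\sum_{i=0}^{\lfloor t\rfloor-r}\varphi\big(\tilde\xi(f_1^i),\dots,\tilde\xi(f_m^i)\big).$$

\begin{thm}\label{local}
For every $d\ge1$ and every regular $a$, the limit $\mathfrak m(a)=\lim_{t\to\infty}t^{-1}\EE_{\MM_a}\Phi_t$ exists. Moreover,
$$\MM_a\big(|\Phi_t-\EE_{\MM_a}\Phi_t|\ge x\sqrt{rt}\big)\le2\e^{-x^2/2},\qquad
|\mathfrak m(a)-\mathfrak m(a')|\le\sqrt r\,\|a-a'\|_2 .$$
\end{thm}

\begin{proof}
Almost every time belongs to at most $r$ of the intervals $[i,i+r]$. So $\Phi_t$ is a $\sqrt{rt}$-Lipschitz function of finitely many orthonormal coordinates of $\tilde\xi$. Theorem \ref{main} and \eqref{BL} give the tail bound.

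Fix an integer $\tau\ge r$ and write $t=K\tau+s$ with $0\le s<\tau$. Define a measure $\MM'$ as follows. Sample $\xi$. Then run a free polymer of length $\tau$, start another from its endpoint, and so on, ending with one of length $s$. The starting point of each piece is independent of the noise in its slab. Hence the restrictions of $\tilde\xi$ to the full slabs are independent, and each has the law that corresponds to a polymer of length $\tau$. Therefore
$$|\EE_{\MM'}\Phi_t-K\EE_{\MM_a}\Phi_\tau|\le(Kr+\tau)\|\varphi\|_\infty ,$$
where the last expectation refers to length $\tau$.

The density $\D\MM'/\D\MM_a$ is $Z_t$ divided by the product of the partition functions of the pieces. So
$$\Ent(\MM'|\MM_a)=\EE F_t-K\EE F_\tau-\EE F_s .$$
Let $p=\lim t^{-1}\EE F_t(a)$. By \eqref{T1},
$$\limsup_{t\to\infty}\Big|\frac{\EE_{\MM_a}\Phi_t}t-\frac{\EE_{\MM_a}\Phi_\tau}\tau\Big|
\le\sqrt{2r\Big(p-\frac{\EE F_\tau}\tau\Big)}+\frac{r\|\varphi\|_\infty}\tau .$$
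The right side tends to zero as $\tau\to\infty$, so the limit $\mathfrak m(a)$ exists.

Finally, let $b=a'-a$ and $G(u)=\EE\log\EE_\PP\e^{\cH_{a+ub}(X)}$. By \eqref{total}, $G''\le t\|b\|_2^2$. Thus
$$\Ent(\MM_a|\MM_{a'})=G(1)-G(0)-G'(0)\le\tfrac12t\|b\|_2^2 .$$
A second use of \eqref{T1} gives $|\EE_{\MM_a}\Phi_t-\EE_{\MM_{a'}}\Phi_t|\le\sqrt r\,t\|b\|_2$.
\end{proof}

\end{document}
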